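\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{question}[equation]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ess}{\mathsf{Ess}}
\newcommand{\ee}{\mathbf{e}}

\title{Ergodicity of step function skew products\\ when the base or the cocycle is prescribed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that almost every mean-zero step function defines an ergodic skew product over any interval exchange transformation satisfying an explicit Diophantine condition that is much weaker than linear recurrence. The jumps may be chosen arbitrarily and one discontinuity is enough. We also show that \emph{every} mean-zero step function defines an ergodic skew product, in the closed group generated by its values, over almost every interval exchange transformation. This answers a question of Chaika and Robertson.
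\end{abstract}

\section{Introduction}

Write $\mu$ for Lebesgue measure on $X=[0,1)$ and let $T$ be an invertible, ergodic, measure-preserving transformation of $(X,\mu)$. An integrable function $f:X\to\R$ determines the \textbf{skew product} $T_f(x,t)=(Tx,t+f(x))$ on $X\times\R$, whose iterates record the Birkhoff sums $S_nf=f+f\circ T+\cdots+f\circ T^{n-1}$. When $f$ has mean zero $T_f$ is conservative \cite{Atk,Sch}. Our concern is whether it is ergodic when $f$ is a step function and $T$ is an \textbf{interval exchange transformation} (IET): a map that cuts $X$ into $b\ge2$ half-open intervals of lengths $\lambda_1,\dots,\lambda_b$ and rearranges them by translations according to a permutation $\pi$. We always take $\pi$ irreducible.

Over rotations much is known, through work of Oren \cite{Ore} and of Conze and Pi\k{e}kniewska \cite{CP} among others. On more intervals Conze and Fr\k{a}czek \cite{CF} found ergodic examples over IETs of periodic type, and Fr\k{a}czek and Ulcigrai \cite{FU} found non-ergodic ones in which $f$ is constant on the exchanged intervals. Chaika and Robertson \cite{CR} proved that $T_f$ is ergodic for linearly recurrent $T$ and almost every mean-zero step function $f$. Argentieri, Berk and Trujillo \cite{ABT} extended this to almost every $T$ and almost every $f$. Both proofs need the jumps of $f$ to generate a dense subgroup of $\R$, and both need a power saving in the Birkhoff sums. Our first theorem removes these two requirements.

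Put $\chi_p=1_{[0,p)}-p$. The mean-zero step functions with $d$ discontinuities are the functions
\begin{equation}\label{eq:step}
f=v_1\chi_{p_1}+\cdots+v_d\chi_{p_d}
\end{equation}
with distinct $p_i\in(0,1)$ and non-zero $v_i\in\R$. We call the $v_i$ the \textbf{jumps} of $f$. For an IET let $D=\{\lambda_1+\cdots+\lambda_\alpha:1\le\alpha<b\}$. The \textbf{Keane condition} asks that $D\cap T^{-n}D=\varnothing$ for all $n\ge1$. It holds for almost every $\lambda$ and implies minimality \cite{Kea}. Let $\eta(n)$ be the length of the shortest interval into which $D\cup\cdots\cup T^{-n}D$ cuts $X$, and put
\[
E(N)=\eta(1)+\cdots+\eta(N).
\]

\begin{theorem}\label{thm:base}
Fix $d\ge1$ and $\gamma>2/(d+2)$. Let $T$ be an IET satisfying the Keane condition and
\begin{equation}\label{eq:dioph}
E(N)\ge(\log N)^\gamma\quad\text{for infinitely many }N.
\end{equation}
For all non-zero $v_1,\dots,v_d$ and almost every $(p_1,\dots,p_d)$ the skew product defined by \eqref{eq:step} is ergodic on $X\times\R$.
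\end{theorem}

Linear recurrence means $\inf n\eta(n)>0$, and it gives $E(N)\ge c\log N$. Almost every IET satisfies such a bound infinitely often (Corollary~\ref{cor:typical}). Theorem~\ref{thm:base} therefore contains the main theorems of \cite{CR} and \cite{ABT}. But \eqref{eq:dioph} also allows $n\eta(n)\to0$, so $T$ need not resemble a linearly recurrent map along any sequence of scales. We deduce the theorem from a dichotomy, Theorem~\ref{thm:dichotomy}, that holds over \emph{every} ergodic transformation of $X$.

In all of these results the admissible $f$ depend on $T$, and nothing is said about any particular function. Our second theorem removes the words ``almost every $f$'' from \cite{ABT}.

\begin{theorem}\label{thm:cocycle}
Let $f\ne0$ be any mean-zero step function \eqref{eq:step} and let $H$ be the closed subgroup of $\R$ generated by its values. For every irreducible $\pi$ and almost every $\lambda$ the skew product $T_f$ is ergodic on $X\times H$.
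\end{theorem}

The case $f=1_{[0,1/2)}-1_{[1/2,1)}$ and $H=\Z$ answers \cite[Question~1.4]{CR}. Berk and Trujillo \cite{BT} settled that case for symmetric permutations and left the other permutations open. They also observed that this $f$ can be a coboundary, so some IETs must be excluded.

Section~\ref{sec:outline} reduces the two theorems to statements proved in Sections~\ref{sec:dichotomy} and~\ref{sec:jumps}. We do not settle the following form of \cite[Question~1.3]{CR}, although Theorem~\ref{thm:dichotomy} shows that a negative answer requires Birkhoff sums of size $N^{1-o(1)}$.

\begin{question}
Can \eqref{eq:dioph} be replaced by unique ergodicity in Theorem~\ref{thm:base}?
\end{question}

\section{Reductions and tools}\label{sec:outline}

Call $s\in\R$ an \textbf{essential value} of $f$ if every $T_f$ invariant set is invariant, up to a null set, under $(x,t)\mapsto(x,t+s)$. The essential values form a closed subgroup $\ess(f)$ of $\R$, and $T_f$ is ergodic exactly when $\ess(f)=\R$ \cite[Section~5]{Sch}. Theorem~\ref{thm:base} comes from the next two results, the second of which is proved in Appendix~\ref{apx:rate}.

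\begin{theorem}\label{thm:dichotomy}
Let $T$ be any invertible, ergodic, measure-preserving transformation of $(X,\mu)$. Fix $g\in L^1(\mu)$ with mean zero and non-zero $v_1,\dots,v_d$. Put $f_p=g+\sum_iv_i\chi_{p_i}$. For almost every $p\in X^d$, either $T_{f_p}$ is ergodic or, for every $\gamma>2/(d+2)$,
\begin{equation}\label{eq:large}
\|S_Nf_p\|_1\ge N\exp\big(-(\log N)^\gamma\big)\quad\text{for all large }N.
\end{equation}
\end{theorem}

\begin{proposition}\label{prop:rate}
Let $f$ be a mean-zero step function. There are $c=c(b)>0$ and $C=C(f,b)$ such that every IET on $b$ intervals with the Keane condition satisfies
\[
\|S_nf\|_1\le C\big(ne^{-cE(N)}+N\big)\quad\text{for all }n,N\in\N.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:base} assuming these results]
Since $E(N)\to\infty$ we have $\|S_nf\|_1/n\to0$ for every mean-zero step function, so $T$ is ergodic. We may assume $\gamma<1$. Taking $n=N^2$ with $N$ as in \eqref{eq:dioph} shows that \eqref{eq:large} fails for every such function and every exponent strictly between $2/(d+2)$ and $\gamma$. Apply Theorem~\ref{thm:dichotomy} with $g=0$.
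\end{proof}

Theorem~\ref{thm:cocycle} comes from the following statement.

\begin{theorem}\label{thm:jumps}
Fix $f$ as in \eqref{eq:step} and an irreducible $\pi$. For almost every $\lambda$ all the jumps of $f$ are essential values.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:cocycle} assuming Theorem~\ref{thm:jumps}]
If the jumps generate a dense subgroup we are done. Otherwise they generate $h\Z$ for some $h>0$, and $f\equiv f(0)\pmod h$. A bounded $T_f$ invariant function $\Phi$ then has period $h$ in $t$, and its Fourier coefficients satisfy $w_m(Tx)e^{2\pi imf(0)/h}=w_m(x)$. Any given number other than $1$ is an eigenvalue of only a null set of IETs \cite{Cha}. So for almost every $\lambda$ we have $w_m=0$ unless $mf(0)/h\in\Z$, in which case $w_m$ is constant. Thus $\Phi$ depends only on $t$ modulo $H$. This is ergodicity if $H=\R$. If $H=h'\Z$ with $h'>0$, apply it to the set obtained by thickening an invariant subset of $X\times H$ by $[0,h')$.
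\end{proof}

Theorems~\ref{thm:dichotomy} and~\ref{thm:jumps} are proved in the same two steps.
\begin{enumerate}
\item If the conclusion about essential values fails then, outside a small set $Z_k$, no orbit segment of length about $2^k$ joins two good points and has a small Birkhoff sum. This is seen by perturbing the parameter, which is $p$ in the first theorem and $\lambda$ in the second.
\item So few returns force the Birkhoff sums to be nearly linear in size.
\end{enumerate}
Comparing nearby orbits to gain invariance is an idea of Ratner \cite{Rat}. Its combination with density points in parameter space and a pigeonhole count of returns is due to Chaika and Robertson \cite{CR}, and invariant objects depending measurably on the parameter appear in \cite{ABT}. The new ingredients here are Lemma~\ref{lem:colour}, the use of Bessel's inequality in Section~\ref{sec:dichotomy}, and the perturbation of the base in Section~\ref{sec:jumps}.

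The first step uses the following lemma, proved in Appendix~\ref{apx:invariant}.

\begin{lemma}\label{lem:family}
Let $\Omega$ be a standard Borel space. For $\omega\in\Omega$ let $T_\omega$ be an invertible, ergodic, measure-preserving transformation of $(X,\mu)$ and let $f_\omega\in L^1(\mu)$ have mean zero, both jointly measurable in $(x,\omega)$. There is a countable family $\mathcal F$ of measurable functions $\Psi(x,\omega,t)$ on $X\times\Omega\times\R$, closed under negation and rational translation of $t$, such that the following hold for every $\omega$.
\begin{enumerate}[label=\textup{\textbf{I\arabic*}}]
\item\label{i1} Each $\Psi(x,\omega,\cdot)$ is continuously differentiable, with $|\Psi|\le1$ and $|\partial_t\Psi|\le1$.
\item\label{i2} For almost every $x$ one has $\Psi(T_\omega^nx,\omega,t+S_nf_\omega(x))=\Psi(x,\omega,t)$ for all $n\in\N$ and $t\in\R$.
\item\label{i3} If $s\in\ess(f_\omega)$ then every $\Psi(x,\omega,\cdot)$ has period $s$ for almost every $x$. Otherwise there is $\Psi\in\mathcal F$ for which this fails for almost every $x$.
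\end{enumerate}
\end{lemma}

In particular the conditions $s\in\ess(f_\omega)$ and $\ess(f_\omega)=\R$ define measurable subsets of $\Omega$. For the second step, say that a set $Z$ \textbf{blocks $\delta$-returns to $G$ at scale $k$} if, for almost every $x$ and all $2^k\le n<2^{k+1}$,
\[
x\in G\setminus Z\ \text{ and }\ T^nx\in G\setminus Z\quad\Longrightarrow\quad|S_nf(x)|\ge\delta.
\]

\begin{lemma}\label{lem:colour}
Let $\mu(G)>0$ and $0<M\le K$. Suppose that $Z_k$ blocks $\delta$-returns to $G$ at scale $k$ for each $k_0\le k<K$, and that no point of $G$ lies in more than $M$ of these sets. If $L>0$ and $\|S_nf\|_1\le L$ for all $n<2^K$ then
\[
2^{K-k_0-1}\mu(G)\le\Big(1+\frac{4L}{\delta\mu(G)}\Big)\Big(\frac{3eK}{M}\Big)^M.
\]
\end{lemma}

\begin{proof}
For each $n<2^K$ the conditions $T^nx\in G$ and $|S_nf(x)|<2L/\mu(G)$ hold together on a set of measure at least $\mu(G)/2$. So we can fix $x$, with orbit avoiding the exceptional null sets, for which they hold at $2^{K-1}\mu(G)$ or more times $0\le n<2^K$. Divide the range of these sums into at most $1+4L/(\delta\mu(G))$ half-open intervals of length $\delta$. Colour each such time $n$ by
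\begin{itemize}
\item the interval containing $S_nf(x)$, and the residue of $n$ modulo $2^{k_0}$;
\item the set $\{k:T^nx\in Z_k\}$ and, for each $k$ in it, the residue of $\lfloor n/2^k\rfloor$ modulo $3$.
\end{itemize}
The second item takes at most $\sum_{m\le M}\binom Km3^m\le(3eK/M)^M$ values, so it suffices to show that no colour is repeated. If $n<n'$ share a colour then $2^k\le n'-n<2^{k+1}$ for some $k_0\le k<K$, and $|S_{n'-n}f(T^nx)|<\delta$. One of $T^nx$ and $T^{n'}x$ therefore lies in $Z_k$, and hence both do. But $\lfloor n'/2^k\rfloor-\lfloor n/2^k\rfloor$ is $1$ or $2$, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:dichotomy}}\label{sec:dichotomy}

Moving $p_i$ inside a gap of an orbit segment of length $n$ changes the Birkhoff sum linearly, with slope $-nv_i$. This forces a non-constant invariant function to oscillate in $p_i$ at one end of the segment, and Bessel's inequality limits how often that can happen.

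\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
Apply Lemma~\ref{lem:family} with $\Omega=X^d$, and write $|\cdot|$ for Lebesgue measure. For $\Psi\in\mathcal F$ and rational $0<a\le1/2$ put
\[
A=\{(x,p):\partial_t\Psi(x,p,t)\ge a\text{ for all }|t|\le2a\}.
\]
Write $p[i,r]$ for $p$ with its $i$th coordinate replaced by $r$, and $I_l(r)$ for the half-open dyadic interval of length $2^{-l}$ containing $r$. For $k_0\in\N$ let $G$ be the set of $(x,p)\in A$ such that
\[
|\{r\in I_l(p_i):(x,p[i,r])\notin A\}|\le\tfrac a8\,2^{-l}\quad\text{for all }i\text{ and all }l\ge k_0.
\]
By the Lebesgue density theorem these sets increase to almost all of $A$ as $k_0\to\infty$. By \ref{i3}, for almost every $p$ with $T_{f_p}$ not ergodic, one of the countably many triples $(\Psi,a,k_0)$ gives a section $G_p\subset X$ of positive measure. So we fix the triple and prove \eqref{eq:large} for almost every $p$ with $\mu(G_p)>0$.

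Let $h_I$ be $1$ on the right half of an interval $I$ and $-1$ on the left half. Define
\[
W_{i,l}(x,p,t)=2^l\int_{I_l(p_i)}h_{I_l(p_i)}(r)\,\Psi(x,p[i,r],t)\,dr,
\qquad
Q_l(x,p)=\sum_{i=1}^d\int_{-2}^2W_{i,l}(x,p,t)^2\,dt.
\]
Bessel's inequality for the Haar system gives $\sum_l\int W_{i,l}^2\,dp_i\le1$, whence
\begin{equation}\label{eq:bessel}
\sum_{l\ge0}\iint Q_l\,dx\,dp\le4d.
\end{equation}
Put $c=a^3\min_iv_i^2/128$. For $j$ so large that $2^{-j}\max_i|v_i|\le a$, let $Z_{j,k}$ be the set of $(x,p)$ with at least one of the following properties.
\begin{enumerate}[label=\textup{\textbf{Z\arabic*}}]
\item\label{z1} $Q_{k+j}(x,p)\ge c4^{-j}$.
\item\label{z2} For every $i$ the interval $I_{k+j}(p_i)$ meets $\{T^mx:0\le m<2^{k+1}\}$.
\end{enumerate}

\begin{claim}
For almost every $p$ and all $k\ge k_0$ the section $(Z_{j,k})_p$ blocks $1$-returns to $G_p$ at scale $k$.
\end{claim}

\begin{proof}[Proof of claim]
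Suppose $(x,p)\in G\setminus Z_{j,k}$ and $2^k\le n<2^{k+1}$ and $|S_nf_p(x)|<1$. As \ref{z2} fails, some $I=I_{k+j}(p_i)$ contains none of $x,\dots,T^{n-1}x$. Let $r_0$ be the midpoint of $I$. There is then a number $s$ with
\[
S_nf_{p[i,r]}(x)=s-nv_i(r-r_0)\quad\text{for all }r\in I.
\]
Here $|nv_i(r-r_0)|\le2^{-j}|v_i|\le a$, so $|s|\le1+a$. After discarding a null set of $(x,p)$, property \ref{i2} gives
\[
\Psi(T^nx,p[i,r],t+s)=\Psi(x,p[i,r],t+nv_i(r-r_0))
\]
for almost every $r\in I$ and all $t$. Hence $W_{i,k+j}(T^nx,p,t+s)-W_{i,k+j}(x,p,t)$ is the average over $r\in I$ of
\[
h_I(r)\big(\Psi(x,p[i,r],t+nv_i(r-r_0))-\Psi(x,p[i,r],t)\big).
\]
Take $|t|\le a$ and multiply this expression by the sign of $v_i$. The result is at least $an|v_i||r-r_0|$ when $(x,p[i,r])\in A$, and by \ref{i1} it is always at least $-n|v_i||r-r_0|$. The average of $|r-r_0|$ is $|I|/4$, so the definition of $G$ gives
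\[
|W_{i,k+j}(T^nx,p,t+s)-W_{i,k+j}(x,p,t)|\ge n|v_i||I|\Big(\frac a4-\frac a8\Big)\ge\frac{a|v_i|}8\,2^{-j}.
\]
Taking norms in $L^2[-a,a]$ and using $|t+s|\le2$ we get
\[
Q_{k+j}(T^nx,p)^{1/2}+Q_{k+j}(x,p)^{1/2}\ge2\sqrt c\,2^{-j}.
\]
Since $(x,p)$ does not satisfy \ref{z1}, the point $(T^nx,p)$ does.
\end{proof}

For fixed $x$ the set of $p$ satisfying \ref{z2} has measure at most $2^{(1-j)d}$. Put $K_j=2^{(d+2)j}$. By \eqref{eq:bessel},
\[
\sum_{k<K_j}|Z_{j,k}|\le\frac{4d}c4^j+K_j2^{(1-j)d}=O(4^j).
\]
Divide by $j^24^j$ and sum over $j$. By Tonelli's theorem almost every $p$ satisfies $\sum_{k<K_j}\mu((Z_{j,k})_p)\le j^24^j$ for all large $j$. Fix such a $p$ with $\mu(G_p)>0$ for which the claim holds.

Given a large $K$, choose $j$ with $K_{j-1}<K\le K_j$ and put $M=j^34^j=O(K^{2/(d+2)}\log^3K)$. The points lying in more than $M$ of the sets $(Z_{j,k})_p$ with $k<K$ have measure at most $1/j\le\mu(G_p)/2$. Remove them from $G_p$ and apply Lemma~\ref{lem:colour} to obtain
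\[
\max_{n<2^K}\|S_nf_p\|_1\ge2^K\exp\big(-O(K^{2/(d+2)}\log^4K)\big).
\]
Finally, given a large $N$ take $K$ with $N^2\le2^K<2N^2$. By subadditivity the left-hand side is at most $2^K\|S_Nf_p\|_1/N+N\|f_p\|_1$, and \eqref{eq:large} follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:jumps}}\label{sec:jumps}

Throughout this section $\pi$ and $f$ are fixed and $P=\{p_1,\dots,p_d\}$. Let $\Delta$ be the simplex of length vectors, write $T=T_\lambda$, and let $|\cdot|$ denote normalized Lebesgue measure on $\Delta$ or $X\times\Delta$.

We can no longer move the $p_i$. Instead we look at the sums of the $\chi_{p_i}$ over Rauzy--Veech towers. If these stay bounded, a direct argument produces essential values. If they are large, a change of $\lambda$ too small to alter the itinerary of an orbit segment slides that segment across $P$.

\subsection{The discontinuities are usually well separated}

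Let $\eta_P(n)$ be the length of the shortest interval into which $X$ is cut by the points $T^{-m}z$ with $z\in D\cup P$ and $0\le m\le n$. We set $\eta_P(n)=0$ if $D$ meets $P$ or if two of these points coincide.

\begin{lemma}\label{lem:separated}
For every $\epsilon>0$ there is $c>0$ such that $|\{\lambda:n\eta_P(n)\le c\}|<\epsilon$ for all $n\in\N$.
\end{lemma}

\begin{proof}
Put $\tau_\alpha=\pi(\alpha)-\alpha$ and fix $\lambda\in\Delta$. Following \cite{Mas82}, form the polygon whose upper sides are the vectors $(\lambda_\alpha,\tau_\alpha)$ in their natural order and whose lower sides are the same vectors in the order given by $\pi$. Both broken lines run from $(0,0)$ to $(1,0)$. Glue corresponding sides, and mark the vertices and the points $(p_i,0)$. For $s$ in the bounded interval where $\lambda-s\tau\in\Delta$, the flow in direction $(s,1)$ on this translation surface has first return map $T_{\lambda-s\tau}$ to $X\times\{0\}$, with bounded return times. Points of $D$ flow into vertices before they return.

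Suppose $\eta_P(n)\le\rho$ for $T_{\lambda-s\tau}$. If $\eta_P(n)=0$ there is a saddle connection in the direction of the flow. Otherwise flow the interior of a shortest interval through $n+1$ returns. It sweeps out an immersed open parallelogram that contains no marked point and has one on each side parallel to the flow. Either way there is a saddle connection with holonomy $(h_1,h_2)$ such that $|h_2|=O(n)$ and $|h_1-sh_2|\le\rho$.

For small $\rho$ such a saddle connection has $|h_2|$ bounded below and length $O(|h_2|)$, and it accounts for a set of $s$ of measure at most $2\rho/|h_2|$. On a fixed surface there are $O(L^2)$ saddle connections of length at most $L$ \cite{Mas90}; marked points are allowed, as one sees on a branched cover. Summing over dyadic ranges of $|h_2|$ shows that these $s$ have measure $O(\rho n)$. Take $\rho=c/n$. On every line parallel to $\tau$ the measure of $\{n\eta_P(n)\le c\}$ thus tends to zero with $c$, uniformly in $n$. Fubini's theorem and dominated convergence finish the proof.
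\end{proof}

\begin{corollary}\label{cor:typical}
For every $\epsilon>0$ there is $c>0$ such that $|\{\lambda:E(2^K)<cK\}|<\epsilon$ for all $K\in\N$. Almost every $\lambda$ satisfies $\limsup E(N)/\log N>0$ and $\limsup N\eta_P(3N)>0$.
\end{corollary}

\begin{proof}
We have $E(2^K)\ge\frac12\sum_{k=1}^K2^k\eta_P(2^k)$. By Lemma~\ref{lem:separated} and Markov's inequality, at least half of the terms exceed a fixed constant outside a set of measure less than $\epsilon$. The last assertions follow from Fatou's lemma.
\end{proof}

From now on we ignore the null set of $\lambda$ for which the Keane condition or one of these two properties fails. The remaining IETs are ergodic by Proposition~\ref{prop:rate}.

\subsection{Bounded sums across a discontinuity give essential values}

The next lemma is a variant of a standard criterion (cf.\ \cite{CF,CP}).

\begin{lemma}\label{lem:across}
Fix $\lambda$, an index $i$ and constants $c,L>0$. Suppose that for infinitely many $N$ we have $N\eta_P(3N)\ge c$ and there is $n$ such that at least $cN$ integers $m$ satisfy
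\[
1\le m\le N,\qquad1\le n-m\le N,\qquad\operatorname{dist}\big(S_nf(T^{-m}p_i),\ess(f)\big)\le L.
\]
Then $v_i\in\ess(f)$.
\end{lemma}

\begin{proof}
Put $\rho=\eta_P(3N)/2$ and $z=T^{-N}p_i$. Note that $z\ne0$, because $T^{-1}0\in D$. The interval $(z-2\rho,z+2\rho)$ contains none of the points defining $\eta_P(3N)$ other than $z$, so $T^m$ translates it for $m\le3N$. The intervals $J_m=(T^mp_i-\rho,T^mp_i+\rho)$ with $|m|\le N$ therefore avoid $P$, except that $p_i\in J_0$. They are also disjoint, since otherwise $T^{-l}z$ would lie within $2\rho$ of $z$ for some $1\le l\le2N$.

Let $\Xi$ be the union of the left halves of the $J_{-m}$ over the integers $m$ in the statement, so that $\mu(\Xi)\ge c^2/2$. For $x\in\Xi$ we have $T^n(x+\rho)=T^nx+\rho$ and $S_nf(x+\rho)=S_nf(x)-v_i$. Moreover $S_nf(x)$ is congruent modulo $\ess(f)$ to a number $s(x)$ with $|s(x)|\le L+|v_i|$.

Let $\Psi$ be any function from Lemma~\ref{lem:family}, with the parameter suppressed, and put $U(x,t)=|\Psi(x+\rho,t)-\Psi(x,t)|$. By \ref{i2} and \ref{i3},
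\[
|\Psi(x,t+v_i)-\Psi(x,t)|\le U(x,t+v_i)+U(T^nx,t+s(x))
\]
for almost every $x\in\Xi$. Integrate over $\Xi\times\R$ against $e^{-|t|}\,dx\,dt$. As $N\to\infty$ the right-hand side tends to zero, because $s(x)$ is bounded and translation is continuous in $L^1$. Since $\mu(\Xi)\ge c^2/2$, the function $x\mapsto\int|\Psi(x,t+v_i)-\Psi(x,t)|e^{-|t|}dt$ cannot be positive almost everywhere. Now apply \ref{i3}.
\end{proof}

If some jump $v_j$ is an essential value then the lemma applies to every $i$, with $n=N+1$ and $L=|v_j|$. So it remains to prove that
\[
\Lambda=\{\lambda:\text{no jump of $f$ is an essential value}\}
\]
is a null set.

\subsection{The towers are usually balanced}

We recall some facts about Rauzy--Veech induction \cite{Vee}. After any number of steps $T$ induces an IET on $b$ intervals with lengths $\lambda'_\alpha$ and return times $q_\alpha$. Here $\lambda=B\lambda'$ for an invertible non-negative integer matrix $B$ with column sums $q_\alpha$, so $\langle q,\lambda'\rangle=1$. The first $q_\alpha$ iterates of the $\alpha$th interval are the \textbf{floors} of the $\alpha$th \textbf{tower}. The floors partition $X$ and $T$ translates each of them. The parameters sharing these steps form the \textbf{cylinder} $\{B\lambda':\lambda'>0,\ \langle q,\lambda'\rangle=1\}$. On a cylinder $q$, the induced permutation and the left-to-right order of the floors are constant. For almost every $\lambda$ the cylinders shrink to $\lambda$ and the floors shrink to points.

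By \textbf{stage $k$} we mean the first step at which $\max q_\alpha\ge2^k$. For $C$ a power of two, call stage $k$ \textbf{$C$-balanced} if the following hold.
\begin{enumerate}[label=\textup{\textbf{B\arabic*}}]
\item\label{b1} All of the numbers $2^k\lambda'_\alpha$ and $2^{-k}q_\alpha$ lie in $[1/C,C]$.
\item\label{b2} Any $C2^k$ consecutive points of an orbit include a complete passage through each tower.
\end{enumerate}

\begin{lemma}\label{lem:balanced}
$\displaystyle\lim_{C\to\infty}\limsup_{K\to\infty}\frac1K\sum_{k\le K}|\{\lambda:\text{stage $k$ is not $C$-balanced}\}|=0$.
\end{lemma}

\begin{proof}
Zorich's acceleration of the induction has an ergodic invariant probability measure equivalent to Lebesgue measure, and the logarithm of the norm of its matrix is integrable \cite{Zor}. Choose a cylinder of that map whose matrix is positive, say of length $l$, and take the $l$th power of the first return map to it. For almost every $\lambda$ this divides the induction, after an initial piece, into blocks with positive matrices $B_1,B_2,\dots$ that are a typical realization of a stationary process with $\log\|B_1\|$ integrable. Here $\|\cdot\|$ is the sum of the entries.

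Each block at least doubles $\min q_\alpha$, and block $j$ multiplies $\max q_\alpha$ by at most $\|B_j\|$. So the first $K$ stages occur by the end of block $K$, and block $j$ contains at most $1+\log_2\|B_j\|$ stages.

Suppose that stage $k$ is in block $j$ and that $B_{j-1},B_j,B_{j+1}$ have norms at most $C'$. The $q_\alpha$ are comparable because $B_{j-1}$ is positive, and the $\lambda'_\alpha$ are comparable because $B_{j+1}$ is positive. Every tower at the end of block $j+1$ has height $O(2^k)$ and passes through every tower of stage $k$. Thus stage $k$ is $C$-balanced with $C$ depending only on $C'$. The upper density of the other stages is at most
\[
\limsup_{K\to\infty}\frac1K\sum_{1<j\le K}(1+\log_2\|B_j\|)\,1_{\{\max(\|B_{j-1}\|,\|B_j\|,\|B_{j+1}\|)>C'\}}.
\]
By the ergodic theorem this tends to zero almost everywhere as $C'\to\infty$. Integrating over $\lambda$, with Fatou's lemma and dominated convergence, gives the result.
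\end{proof}

For a floor $F$ at stage $k$ let $\nu_F\in\Z^b$ count the floors of each tower lying to the left of $F$. The left endpoint of $F$ is $\langle\nu_F,\lambda'\rangle$. Let $F_i$ be the floor containing $p_i$. Put
\[
s_i=\nu_{F_i}-p_iq,\qquad\sigma=\max_i|s_i'|,
\]
where $s_i'$ is the orthogonal projection of $s_i$ to $q^\perp$. The sum of $\chi_{p_i}$ along a passage through tower $\alpha$ differs from the $\alpha$th entry of $s_i$ by at most $1$.

\begin{lemma}\label{lem:sigma}
Fix $\lambda\in\Lambda$ and $C,c>0$, and write $N=C2^k$. For every $\sigma_0$ only finitely many $C$-balanced stages $k$ satisfy both $N\eta_P(3N)\ge c$ and $\sigma<\sigma_0$.
\end{lemma}

\begin{proof}
Suppose there are infinitely many. Since $p_i\in F_i$ we have $|\langle s_i,2^k\lambda'\rangle|\le C$, while $\langle q/|q|,2^k\lambda'\rangle\ge1/C$. So the bound on $s_i'$ gives a bound on $s_i$. The sums of $f$ along passages through towers are therefore bounded at these stages.

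By \ref{b2} the orbit of $p_1$ makes a passage through the first tower within the times $[-N,-1]$, starting at $-m_0$ say, and another within $[1,N]$, starting at $m_1$. Put $n=m_0+m_1$. The segment between these starting times consists of at most $2C^2$ passages, so $S_nf(T^{-m_0}p_1)$ is bounded. For $0\le l<q_1$ the points $T^{l-m_0}p_1$ and $T^{l+m_1}p_1$ share a floor, and these floors are distinct. Hence
\[
|S_nf(T^{l-m_0}p_1)-S_nf(T^{-m_0}p_1)|\le|v_1|+\cdots+|v_d|.
\]
As $q_1\ge N/C^2$, Lemma~\ref{lem:across} gives $v_1\in\ess(f)$, contrary to $\lambda\in\Lambda$.
\end{proof}

\subsection{Conditions \ref{g1} through \ref{g5} usually hold}

Assume from here on, for a contradiction, that $|\Lambda|>0$. Apply Lemma~\ref{lem:family} with $\Omega=\Lambda$. By \ref{i3}, for almost every $(x,\lambda)\in X\times\Lambda$ there are $\Psi_i\in\mathcal F$, rationals $r_i$ and a rational $\delta>0$ such that
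\[
\Psi_i(x,\lambda,t)>r_i>\Psi_i(x,\lambda,t+v_i)\quad\text{for all }|t|\le\delta\text{ and all }i.
\]
One choice of these data works on a set $A\subset X\times\Lambda$ of positive measure, on which we may assume that the identities in \ref{i2} hold. Those identities then give
\begin{equation}\label{eq:forbidden}
(x,\lambda)\in A\ \text{ and }\ (T^nx,\lambda)\in A\quad\Longrightarrow\quad|S_nf(x)\pm v_i|>\delta\ \text{ for all }i\text{ and both signs}.
\end{equation}

A \textbf{cell} at stage $k$ is the set of $(x,\lambda)$ with $\lambda$ in a given cylinder and $x$ in a given floor $F$, belonging to tower $\alpha$ say. On it we use the affine coordinates
\[
y=2^k\lambda',\qquad u=2^kx-\langle\nu_F,y\rangle,
\]
which range over $y>0$, $\langle q,y\rangle=2^k$ and $0\le u<y_\alpha$. This is a subset of a $b$-dimensional affine space parallel to $\R\times q^\perp$, and balls will be Euclidean balls in that space. For $Y\subset X\times\Delta$ let $\mathsf M_kY(x,\lambda)$ be the supremum of the proportion of $Y$ in balls that are centred at $(x,\lambda)$ and contained in its cell. The Hardy--Littlewood inequality gives, in each cell $\Gamma$,
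\begin{equation}\label{eq:maximal}
|\Gamma\cap\{\mathsf M_kY\ge\kappa\}|\le3^b\kappa^{-1}|\Gamma\cap Y|.
\end{equation}

Suppose stage $k$ is $C$-balanced and put $N=C2^k$. Implied constants in this subsection and the next depend only on $C$, $b$ and $d$. For $0\le m\le2N$ let $F(m)$ be the floor containing $T^mx$. The $u$ coordinate is unchanged as an orbit climbs a tower. On entering the next tower it changes by $\langle w,y\rangle$, where $w\in\{0,\pm1\}^b$ is determined by the cylinder and the two towers. So the $u$ coordinate of $T^mx$ is
\begin{equation}\label{eq:offset}
u+\langle w_m,y\rangle,\qquad w_m\in\Z^b,\quad|w_m|=O(1),
\end{equation}
where $w_m$ depends only on the cylinder and the floors visited. Put $h_{i,m}=2^k(T^mx-p_i)$. Since $2^kp_i=p_i\langle q,y\rangle$ we have
\begin{equation}\label{eq:h}
h_{i,m}=u+\langle s_i+w_{i,m},y\rangle,\qquad w_{i,m}=w_m+\nu_{F(m)}-\nu_{F_i},\qquad|w_{i,m}|=O(1+|h_{i,m}|).
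\end{equation}
The last bound holds because at most $C|h_{i,m}|$ floors lie between $F(m)$ and $F_i$.

There is $c_0=c_0(b,d)\in(0,1)$ such that some unit vector $\ee\in q^\perp$ satisfies $|\langle z,\ee\rangle|\ge c_0|z|$ whenever $z$ is one of the vectors $s_i'$ or $s_i'-s_j'$. Indeed each of these boundedly many conditions excludes only a small part of the unit sphere. Choose $\ee$ depending only on the cylinder and the floors $F_i$. When $\sigma>0$ put $a_i=\langle s_i',\ee\rangle/\sigma$. Thus $c_0\le\max_i|a_i|\le1$. Finally put $R=1+2C/c_0$.

Given positive constants $\rho,\theta,\kappa,\sigma_0$ consider the following conditions on $(x,\lambda)$ at stage $k$, in which $0\le m,m'\le2N$.
\begin{enumerate}[label=\textup{\textbf{G\arabic*}}]
\item\label{g1} Stage $k$ is $C$-balanced and $\sigma\ge\sigma_0$.
\item\label{g2} Each $T^mx$ is at distance at least $\rho2^{-k}$ from $P$ and from the ends of its floor.
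\item\label{g3} If $|h_{i,m}|,|h_{j,m'}|\le R$ and $|a_i-a_j|\ge\theta$ then $|a_jh_{i,m}-a_ih_{j,m'}|\ge\theta^2$.
\item\label{g4} $\mathsf M_kY_k(x,\lambda)<(\rho/8R)^b$, where $Y_k=X\times\{\lambda:2^k\eta_P(2N)\le4R\theta/c_0\}$.
\item\label{g5} $\mathsf M_k(A^{\mathsf c})(x,\lambda)<\kappa$.
\end{enumerate}
Let $Z_k$ be the set of points of $A$ at which they do not all hold.

\begin{lemma}\label{lem:usually}
For every $\epsilon>0$ there are $C$ and $\rho,\theta\in(0,1)$ with $4R\theta/c_0\le\rho/8$ such that, for all $\kappa\in(0,1)$ and $\sigma_0>0$,
\[
\limsup_{K\to\infty}\frac1K\sum_{k\le K}|Z_k|<\epsilon.
\]
\end{lemma}

\begin{proof}
Choose $C$ by Lemma~\ref{lem:balanced} so that the unbalanced stages contribute less than $\epsilon/5$. Choose $c$ by Lemma~\ref{lem:separated} so that $N\eta_P(3N)\ge c$ outside a set of measure $\epsilon/5$. By Lemma~\ref{lem:sigma} the measure of the remaining $\lambda\in\Lambda$ that fail \ref{g1} tends to zero as $k\to\infty$.

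Fix $\lambda$ satisfying \ref{g1}. By \eqref{eq:offset} and \eqref{eq:h} only $O(1)$ integer vectors $w_m$ and $w_{i,m}$ can be involved in a failure of \ref{g2} or \ref{g3}. A failure of \ref{g2} therefore confines $u$ to $O(1)$ intervals of length $2\rho$. For given $w_{i,m}$ and $w_{j,m'}$ the quantity $a_jh_{i,m}-a_ih_{j,m'}$ is affine in $u$ with slope $a_j-a_i$, so a failure of \ref{g3} confines $u$ to $O(1)$ intervals of length $2\theta$. In each floor $u$ ranges over an interval of length at least $1/C$. These failures thus have measure $O(\rho+\theta)$. Choose $\rho$ so that this is less than $\epsilon/5$ for all $\theta\le\rho$.

By Lemma~\ref{lem:separated} we have $\sup_k|Y_k|\to0$ as $\theta\to0$. So for small $\theta$ the inequality \eqref{eq:maximal} shows that \ref{g4} fails on a set of measure less than $\epsilon/5$. It also shows that the points of $A$ failing \ref{g5} have measure at most
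\[
3^b\kappa^{-1}\sum_\Gamma\min(|\Gamma\cap A|,|\Gamma\setminus A|).
\]
This tends to zero by martingale convergence, since the partitions into cells refine as $k$ grows and separate almost all points.
\end{proof}

\subsection{Conditions \ref{g1} through \ref{g5} prevent returns}

\begin{proposition}\label{prop:block}
Let $C,\rho,\theta$ be as in Lemma~\ref{lem:usually}. There are $\kappa$ and $\sigma_0$ such that the following holds for all large $k$. If $(x,\lambda)$ and $(T^nx,\lambda)$ belong to $A\setminus Z_k$ and $N\le n<2N$ then $|S_nf(x)|\ge\delta$.
\end{proposition}

\begin{proof}
Regard $q^\perp$ as a subspace of $\R\times q^\perp$. For $\xi\in\R\times q^\perp$ with $|\xi|\le R$ let $(x_\xi,\lambda_\xi)$ be the point with coordinates $(u,y)+\xi/\sigma$. Take $\sigma_0$ large. By \ref{g1}, \ref{g2} and \eqref{eq:offset} this point is in the cell of $(x,\lambda)$, its orbit visits the same floors up to time $2N$, and it stays at least $\rho2^{-k-1}$ from their ends. The formula for $h_{i,m}$ in \eqref{eq:h} therefore remains valid with the same vectors $s_i$ and $w_{i,m}$. So the value of $h_{i,m}$ at $(x_\xi,\lambda_\xi)$ is
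\begin{equation}\label{eq:slide}
h_{i,m}(\xi)=h_{i,m}+\frac{\langle s_i',\xi\rangle}\sigma+O\Big(\frac{1+|h_{i,m}|}\sigma\Big).
\end{equation}
Along $\xi=t\ee$ the main term is $h_{i,m}+a_it$. When $a_i\ne0$ it vanishes at $t_{i,m}=-h_{i,m}/a_i$, which is non-zero by \ref{g2}. From now on we consider only pairs $(i,m)$ with $0\le m<n$.

For large $k$ every $F_i$ has a neighbouring floor on both sides, and by \ref{b2} the points $x,\dots,T^{n-1}x$ visit both. Taking $i$ with $|a_i|\ge c_0$ shows that some $t_{i,m}$ lies in $(0,R-1]$. Fix a pair $(i,m)$ for which $t_*=t_{i,m}$ is the least positive one of these numbers.

\begin{claim}
No other pair $(j,m')$ has $t_*\le t_{j,m'}<t_*+\theta^2$.
\end{claim}

\begin{proof}[Proof of claim]
Suppose one does. Then $|h_{i,m}|,|h_{j,m'}|\le R$ and
\[
|a_jh_{i,m}-a_ih_{j,m'}|=|a_ia_j|\,|t_{j,m'}-t_*|<\theta^2,
\]
so $|a_i-a_j|<\theta$ by \ref{g3}. It follows that $|h_{i,m}-h_{j,m'}|\le R\theta+\theta^2$ and, by the choice of $\ee$, that $|s_i'-s_j'|/\sigma\le\theta/c_0$. If $\sigma_0$ is large and $|\xi-t_*\ee|\le\rho/8$ then \eqref{eq:slide} gives
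\[
|h_{i,m}(\xi)|\le\rho/4,\qquad|h_{i,m}(\xi)-h_{j,m'}(\xi)|\le4R\theta/c_0\le\rho/8.
\]
Say $m\le m'$, the other case being symmetric. The $(m'-m)$th power of $T_{\lambda_\xi}$ translates the $\rho2^{-k-1}$-neighbourhood of the $m$th point of the orbit of $x_\xi$ onto that of the $m'$th point. These neighbourhoods contain $p_i$ and $p_j$ respectively. Therefore
\[
2^k\big|T_{\lambda_\xi}^{-(m'-m)}p_j-p_i\big|=|h_{i,m}(\xi)-h_{j,m'}(\xi)|\le4R\theta/c_0,
\]
and so $(x_\xi,\lambda_\xi)\in Y_k$. These $\xi$ fill a proportion $(\rho/8R)^b$ of the ball $|\xi|\le R$, contradicting \ref{g4}.
\end{proof}

Put $t=t_*+\theta^2/2$ and $r=\rho\theta^2/8R$. For any pair $(j,m')$ we have $|h_{j,m'}+a_jt|\ge2r$. If $|a_j|\le\rho/2R$ this follows from \ref{g2}, and otherwise it follows from $|t-t_{j,m'}|\ge\theta^2/2$. By the claim, $h_{j,m'}+a_jt$ has the same sign as $h_{j,m'}$ for every pair except $(i,m)$, where the sign is reversed.

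Let $\mathcal B$ be the ball $|\xi-t\ee|\le r$, which lies in $|\xi|\le R$. For large $\sigma_0$ the numbers $h_{j,m'}(\xi)$ have the signs just described throughout $\mathcal B$. Indeed, the error in \eqref{eq:slide} is less than $r$ when $|h_{j,m'}|\le2R$, and the total change is less than $|h_{j,m'}|$ otherwise. So exactly one point of the orbit segment has crossed a point of $P$, and it has crossed only $p_i$. For every $\xi\in\mathcal B$ the $n$th Birkhoff sum of $f$ at $x_\xi$ under $T_{\lambda_\xi}$ is thus $S_nf(x)\pm v_i$.

By \eqref{eq:offset} the map $(x_\xi,\lambda_\xi)\mapsto(T_{\lambda_\xi}^nx_\xi,\lambda_\xi)$ is given in coordinates by $(u,y)\mapsto(u+\langle w_n,y\rangle,y)$. It preserves volume and is $L$-Lipschitz for some $1\le L=O(1)$. The image of $\mathcal B$ lies in the ball of radius $LR/\sigma$ about $(T^nx,\lambda)$, and that ball is inside its cell when $\sigma_0$ is large. Take $\kappa=\frac13(r/LR)^b$. By \ref{g5} at both ends, at most a third of the $\xi\in\mathcal B$ give a point outside $A$ and at most a third give an image outside $A$. Applying \eqref{eq:forbidden} for one of the remaining $\xi$ yields $|S_nf(x)|>\delta$.
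\end{proof}

\subsection{The set $\Lambda$ is null}

\begin{proof}[Proof of Theorem~\ref{thm:jumps}]
Apply Corollary~\ref{cor:typical}, and then Proposition~\ref{prop:rate} with $N=2^{\lfloor K/2\rfloor}$. We obtain $\beta\in(0,1)$ such that, for each large $K$,
\begin{equation}\label{eq:saving}
\max_{n<2^K}\|S_nf\|_1\le2^{(1-\beta)K}
\end{equation}
outside a set of $\lambda$ of measure $|A|/4$. Fix $\epsilon\in(0,1)$ with $(3e/\epsilon)^\epsilon<2^\beta$. Choose constants by Lemma~\ref{lem:usually}, applied with $\epsilon|A|/4$, and by Proposition~\ref{prop:block}. For large $K$ the points lying in more than $\epsilon K$ of $Z_1,\dots,Z_K$ have measure at most $|A|/4$.

By Fubini's theorem there are $\lambda$ satisfying \eqref{eq:saving} and $G\subset A_\lambda$ with $\mu(G)\ge|A|/2$, such that each point of $G$ lies in at most $\epsilon K$ of the sections $(Z_1)_\lambda,\dots,(Z_K)_\lambda$. By Proposition~\ref{prop:block}, $(Z_k)_\lambda$ blocks $\delta$-returns to $G$ at scale $k+\log_2C$ once $k$ exceeds a bound independent of $K$ and $\lambda$. Lemma~\ref{lem:colour} with $M=\epsilon K$ now gives
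\[
2^K\le C''\,2^{(1-\beta)K}(3e/\epsilon)^{\epsilon K}
\]
with $C''$ independent of $K$. This is false for large $K$. Hence $|\Lambda|=0$, and we saw after Lemma~\ref{lem:across} that this suffices.
\end{proof}

\appendix

\section{A measurable family of invariant functions}\label{apx:invariant}

\begin{proof}[Proof of Lemma~\ref{lem:family}]
Let $F_\omega$ be the skew product of $T_\omega$ by $f_\omega$, and put $w(x,t)=e^{-|t|}/2$. For $B$ in a countable algebra generating the Borel sets of $X\times\R$ define the jointly measurable function
\[
\Phi_B(x,\omega,t)=\limsup_{N\to\infty}\frac{\sum_{n<N}(w1_B)(F_\omega^n(x,t))}{\sum_{n<N}w(F_\omega^n(x,t))}\in[0,1].
\]
Each $F_\omega$ is conservative. By Hopf's ratio ergodic theorem \cite[Section~2.2]{Aar}, $\Phi_B(\cdot,\omega,\cdot)$ is the conditional expectation of $1_B$ on the $F_\omega$ invariant sets for the probability measure $w\,dx\,dt$. It is therefore invariant almost everywhere, and the indicator of any invariant set is an almost everywhere limit of such functions. Consequently $s\in\ess(f_\omega)$ if and only if every $\Phi_B(\cdot,\omega,\cdot)$ is almost everywhere unchanged by $t\mapsto t+s$.

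Let $\mathcal F$ be obtained by convolving the $\Phi_B$ in $t$ with a sequence of smooth, compactly supported functions forming an approximate identity, scaling to get \ref{i1}, and including negatives and rational translates. Convolution in $t$ commutes with $F_\omega$, which gives \ref{i2}. The first half of \ref{i3} is clear. If $s\notin\ess(f_\omega)$ then some $\Psi(x,\omega,\cdot)$ fails to have period $s$ for a positive measure set of $x$. That set is $T_\omega$ invariant by \ref{i2}, so it has full measure.
\end{proof}

\section{A rate in the mean ergodic theorem}\label{apx:rate}

Here we prove Proposition~\ref{prop:rate}. It is a quantitative, discrete counterpart of Trevi\~no's criterion \cite{Tre}, which deduces ergodicity of a translation flow from divergence of the integral of the squared systole along its Teichm\"uller geodesic.

Fix $T$ with the Keane condition and let $\mathcal P_n$ be the partition of $X$ into half-open intervals by $D\cup\cdots\cup T^{-n}D$. It has between $n+1$ and $b(n+1)$ atoms, so $\eta(n)\le1/n$. The maps $T,\dots,T^{n+1}$ translate each atom. If $\phi$ is $\mathcal P_n$ measurable then $\phi\circ T$ is $\mathcal P_{n+1}$ measurable. Put $\varepsilon_k=2^k\eta(2^k)$. As $\eta$ is non-increasing,
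\begin{equation}\label{eq:dyadic}
E(2^{k+1})-E(2^k)\le\varepsilon_k\le1.
\end{equation}

\begin{lemma}\label{lem:mesh}
Every atom of $\mathcal P_n$ has length at most $20e^{-E(n)/2}$.
\end{lemma}

\begin{proof}
Let $J$ be an atom and put $L=\lfloor1/|J|\rfloor+1\le2/|J|$. It suffices to show that $E(n)\le3+2\log(2L)$. This is clear if $n<4L$, so assume $n\ge4L$.

There is $1\le q<L$ with $J\cap T^qJ\ne\varnothing$. Then $T^q$ translates $J$ by some $s$ with $|s|<|J|$, and $s\ne0$ by minimality. Consecutive intervals among $J,T^qJ,T^{2q}J,\dots$ overlap, so $T^{lq}J=J+ls$ whenever $lq\le n$. Hence $|s|\le2L/n$.

The map $T^q$ also translates by $s$ the atom $[z,z')$ of $\mathcal P_q$ containing $J$. If $s>0$ then $T^{-q}z'=z'-s$, and if $s<0$ then $T^{-q}z=z-s$. Recalling that $T^{-1}0\in D$, we find in either case two endpoints of atoms of $\mathcal P_{2q}$ at distance $|s|$. So $\eta(m)\le2L/n$ for $m\ge2L$, and
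\[
E(n)\le\sum_{m\le2L}\frac1m+\sum_{m\le n}\min\Big(\frac{2L}n,\frac1m\Big)\le3+2\log(2L).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:contract}
Let $m=2^k$ with $k\ge1$ and let $\phi$ be $\mathcal P_m$ measurable with mean zero. Then $\psi=S_m\phi/m$ is $\mathcal P_{2m}$ measurable and $(1+\varepsilon_{k+1}/96b)\|\psi\|_2^2\le\|\phi\|_2^2$.
\end{lemma}

\begin{proof}
Both $\psi$ and $\psi\circ T$ are $\mathcal P_{2m}$ measurable. Put
\[
V^2=\|\phi\|_2^2-\|\psi\|_2^2=\frac1m\sum_{l<m}\|\phi\circ T^l-\psi\|_2^2.
\]
For some $l<m/2$ the terms with indices $l$ and $l+m/2$ sum to at most $2V^2$. Therefore $\|\phi\circ T^{m/2}-\phi\|_2\le2V$ and
\[
\|\psi\circ T-\psi\|_2=\frac1m\|\phi\circ T^m-\phi\|_2\le\frac{4V}m.
\]
If $\min\psi<r<\max\psi$ then $\{\psi>r\}$ is not invariant, by minimality. So $r$ lies between the values of $\psi$ and $\psi\circ T$ on some atom of $\mathcal P_{2m}$. Integrate over $r$ and apply the Cauchy--Schwarz inequality to the at most $3bm$ atoms. This gives
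\[
\|\psi\|_2\le\max\psi-\min\psi\le\sum_{J\in\mathcal P_{2m}}\big|(\psi\circ T-\psi)|_J\big|\le\Big(\frac{3bm}{\eta(2m)}\Big)^{1/2}\frac{4V}m.
\]
Squaring yields $\|\psi\|_2^2\le96bV^2/\varepsilon_{k+1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rate}]
We may assume $E(N)\ge10$. Let $2^K\le N<2^{K+1}$ and let $k_1$ be least with $E(2^{k_1})\ge E(N)/2$. By \eqref{eq:dyadic} we have $1\le k_1<K$ and
\[
\sum_{k_1<k\le K}\varepsilon_k\ge E(2^K)-E(2^{k_1+1})\ge E(N)/2-3.
\]
Let $\phi$ be the conditional expectation of $f$ on $\mathcal P_{2^{k_1}}$. It differs from $f$ only on atoms containing a discontinuity, so $\|f-\phi\|_1\le Ce^{-E(N)/4}$ by Lemma~\ref{lem:mesh}. Starting from $\phi$, apply Lemma~\ref{lem:contract} successively for $k=k_1,\dots,K-1$. The result is a function $\psi$ with $\|\psi\|_2\le Ce^{-cE(N)}$, where $c=c(b)\in(0,1/4)$. It is a convex combination of the functions $\phi\circ T^l$ with $0\le l<N$, so $\|S_n\phi-S_n\psi\|_\infty\le2N\|f\|_\infty$. Altogether
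\[
\|S_nf\|_1\le n\|f-\phi\|_1+n\|\psi\|_2+2N\|f\|_\infty,
\]
which gives the stated bound.
\end{proof}

\end{document}
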